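\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Rad}{Rad}

\begin{document}

\title[Separatrices of complex flows]{Separatrices of three-dimensional complex flows: Ghys's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi$ be a holomorphic vector field with an isolated singularity at $0\in\C^3$. Assume that $\xi$ is semicomplete, that is, that its solutions are single valued, as happens for every vector field on a compact complex threefold. We prove that $\xi$ has a separatrix and that its second jet at the origin is not zero. This settles Ghys's conjecture in dimension three. No condition is imposed on the reduction of singularities of $\xi$. A degree argument locates a point of the divisor that plays the role of a node, and the nearby trajectories are then followed along closed paths in complex time.
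\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the trajectories that converge to an isolated singular point of an analytic vector field $\xi$ in dimension three. Over the real numbers, Brunella \cite{Bru} proved that such a trajectory always exists. Alonso-Gonz\'alez and Sanz S\'anchez \cite{Alo-S} describe all of them, and build neighborhoods adapted to them, when the reduction of singularities is non-dicritical, hyperbolic and acyclic and satisfies two further conditions. In both works the existence of these trajectories comes from an index count on the divisor. In the hyperbolic case the count produces a node, and an invariant manifold of the node leaves the divisor. Here we work over the complex numbers, we allow an arbitrary reduction, and we ask when one of the converging trajectories is an analytic curve.

A {\em separatrix} of $\xi$ is a germ of irreducible analytic invariant curve through the singular point. In $\C^2$ there is always one, by the theorem of Camacho and Sad \cite{Cam-S}. In $\C^3$ this is false: G\'omez-Mont and Luengo \cite{Gom-L} found isolated singularities with no separatrix, not even a formal one. We show that such examples always have multivalued solutions, in every neighborhood of the singular point.

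A vector field whose solutions are single valued is called {\em semicomplete} (Definition~\ref{def:semicomplete}). The notion was introduced in singularity theory by Rebelo \cite{Reb}. A complete vector field is semicomplete on every open set, so that the local models of the holomorphic flows on complex manifolds are all semicomplete. Ghys asked whether the second jet of such a flow can vanish at an isolated zero. The expected answer, known as Ghys's conjecture, is that it cannot:
\begin{quote}
{\em A semicomplete vector field with an isolated singularity at $0\in\C^n$ has a non-zero second jet at $0$.}
\end{quote}
Rebelo \cite{Reb} proved this for $n=2$ by restricting the vector field to a Camacho--Sad separatrix, and Ghys and Rebelo \cite{Ghy-R} went on to classify the degenerate planar germs. The restriction argument is valid in any dimension, but the separatrix is missing as soon as $n\ge3$. In dimension three there are partial results of Rebelo and Reis under additional hypotheses \cite{Reb-R1,Reb-R2}, and Guillot \cite{Gui} has studied the homogeneous quadratic fields. To our knowledge, both the conjecture and the existence of a separatrix were open for $n=3$.

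Our main result answers the two questions.

\begin{theorem}\label{th:main}
Let $\xi$ be a semicomplete holomorphic vector field on a neighborhood of $0\in\C^3$, with an isolated singularity at the origin. Then:
\begin{enumerate}[(i)]
\item $\xi$ has a separatrix.
\item The second jet of $\xi$ at the origin is not zero.
\end{enumerate}
\end{theorem}

A more precise statement is given in Theorem~\ref{th:main2}. It has the following global consequence, in which the manifold need not be compact or K\"ahler.

\begin{corollary}\label{cor:complete}
Let $p$ be an isolated zero of a complete holomorphic vector field on a complex manifold of dimension three. Then the vector field vanishes at $p$ to order at most two and has a separatrix there. If all the eigenvalues at $p$ are zero, there is an invariant rational curve through $p$. In particular, on a Stein threefold such as $\C^3$, some eigenvalue at $p$ is non-zero.
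\end{corollary}

Let us describe the proof. Only the case of a nilpotent linear part needs an argument. We use the reduction of singularities $\pi:(M,D)\to(\C^3,0)$ of McQuillan and Panazzolo \cite{McQ-P}, the complex counterpart of \cite{Pan}. As a map between spheres, $\xi$ has degree at least two. Comparing it with a radial vector field adapted to $D$, we obtain a point of $D$ near which the foliation is asymptotically radial at a sequence of points. This replaces the Poincar\'e--Hopf count of \cite{Bru,Alo-S}. There are three kinds of such {\em radial points}:
\begin{enumerate}[(I)]
\item {\em Nodes.} Single-valuedness forces the nearby leaves to be periodic. The foliation is then linearizable, and it has a separatrix.
\item {\em Points with a center curve.} This curve is a formal separatrix. It is realized by a solution defined on a sector of time of opening greater than $2\pi$. That solution is single valued, so the curve converges.
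\item {\em Points with a center surface.} After further blow-ups, we construct a closed path in time along which the flow does not preserve volume. This is impossible for a semicomplete vector field.
\end{enumerate}
The argument in (I) is related to the classical integrality of the Kowalevski exponents (see \cite{Gui}). The idea of testing semicompleteness on a wide sector around a formal separatrix, used in (II), appears in Rebelo and Reis \cite{Reb-R2}, in their study of persistent nilpotent singularities. We do not prove the conjecture for $n\ge4$. Remark~\ref{rk:dim4} shows where the method stops.

In Section~\ref{sec:reduction} we recall semicompleteness and fix the reductions of singularities that we use. Radial points are defined and shown to exist in Section~\ref{sec:radial}. Section~\ref{sec:formal} deals with formal separatrices, and Section~\ref{sec:closed} with nodes and center surfaces. The main theorem is proved in Section~\ref{sec:proof}.

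\section{Semicomplete vector fields and their reductions}\label{sec:reduction}

\subsection{Closed paths in time}
Let $\xi$ be a holomorphic vector field on an open set $U$. Every regular leaf carries the {\em time form} $dt$, determined by $dt(\xi)=1$. A path $\gamma$ in such a leaf is {\em closed in time} if $\int_\gamma dt=0$.

\begin{definition}\label{def:semicomplete}
The vector field $\xi$ is {\em semicomplete} on $U$ if every path that is closed in time has equal endpoints.
\end{definition}

In other words, a solution that can be continued in $U$ along a loop of the time plane comes back to its initial value. The property is inherited by open subsets of $U$.

\begin{lemma}\label{lm:divergence}
If $\xi$ is semicomplete on $U\subset\C^3$ and $\gamma$ is closed in time, then
$$\re\int_\gamma\dv\xi\,dt=0.$$
\end{lemma}
\begin{proof}
Integrating $dt$ along $\gamma$ gives a loop in the time plane. All the solutions starting near $\gamma(0)$ can be continued along this loop, and the resulting map is the identity. By Liouville's formula, its Jacobian at $\gamma(0)$ is $\exp\int_\gamma\dv\xi\,dt$.
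\end{proof}

From now on, and until Section~\ref{sec:proof}, {\em $\xi$ is a semicomplete vector field on a neighborhood $U$ of $0\in\C^3$, the origin is its only zero, and its linear part is nilpotent} (possibly zero). We write $x=(x_1,x_2,x_3)$ for the coordinates of $\C^3$.

\subsection{Reductions of singularities}
A vector field is {\em elementary} at a point if it does not vanish there or if its linear part has a non-zero eigenvalue. We use the following result.

\begin{theorem}[McQuillan--Panazzolo \cite{McQ-P}]\label{th:MP}
Consider a holomorphic foliation by curves on a complex threefold. Over a neighborhood of any compact set, there is a finite sequence of weighted blow-ups, which does not modify the regular locus of the foliation, whose final space is a smooth orbifold on which the transformed foliation is locally generated by elementary vector fields.
\end{theorem}

Germs, coordinates and vector fields on an orbifold are always read in its uniformizing charts.

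\begin{definition}\label{def:reduction}
A {\em reduction} of $\xi$ is a proper holomorphic map $\pi$ from a smooth orbifold $M$ onto a neighborhood of $0$, which is an isomorphism over the complement of $0$, such that $D=\pi^{-1}(0)$ is a normal crossings divisor and, near each point of $D$:
\begin{enumerate}[(a)]
\item $x\circ\pi=\mu\,\hat x$, where $\mu$ is a holomorphic function and $\hat x$ is a holomorphic map to $\C^3\setminus\{0\}$.
\item $\pi^*\xi=g\,\eta$, where $g$ is meromorphic and $\eta$ is a holomorphic vector field which is elementary, is tangent to $D$ and has no zeros outside $D$.
\end{enumerate}
\end{definition}

In a chart, $\pi$ is a local biholomorphism outside $D$, and the cardinality of its fibers there is bounded by the order of the group of the chart. Let $e_1,\dots,e_r$ be equations of the branches of $D$ at a point $q$. The functions $\mu$, $g$ and the Jacobian of $\pi$ have no zeros or poles outside $D$. Hence each of them is a unit times a monomial in the $e_i$, with integer exponents. All the exponents of $\mu$ are positive. If $F$ is a unit times $\prod e_i^{n_i}$, then $\eta F/F$ is holomorphic, and
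\begin{equation}\label{eq:cofactor}
\frac{\eta F}{F}(q)=\sum_i n_i\,\frac{\eta e_i}{e_i}(q)\qquad\text{whenever }\eta(q)=0.
\end{equation}

\begin{lemma}\label{lm:reduction}
If $\xi$ has no separatrix, it has a reduction. If we blow up, in a reduction, finitely many points where $\eta$ vanishes, we obtain another reduction.
\end{lemma}
\begin{proof}
Let us see first that the blow-up of a smooth $\eta$-invariant center lifts an elementary vector field $\eta$ to an elementary vector field $\eta'$. The lift is holomorphic because the center is invariant. Let $q'$ be a point over $q$. If $\eta(q)\ne0$, then $\eta'(q')\ne0$. Otherwise, let $\lambda\ne0$ be an eigenvalue at $q$. By the formal Jordan decomposition of $\eta$, there is a non-zero formal function $f$ at $q$ such that $(\eta-\lambda)^jf\to0$ in the Krull topology. Its pull-back to $q'$ is non-zero and has the same property. If $\eta'$ vanished at $q'$ with nilpotent linear part, then $\eta'-\lambda$ would preserve the order of every formal series, a contradiction. This proves the second assertion.

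For the first one, blow up the origin. Then (a) holds, and it persists under further modifications. Now apply Theorem~\ref{th:MP} near the exceptional divisor. Every component of the total divisor is invariant. Indeed, a non-invariant component would be crossed transversally by a leaf, whose image would be a separatrix. It remains to obtain normal crossings. To this end we apply to the divisor the canonical embedded resolution of \cite{Bie-M}. It commutes with local isomorphisms, so it is defined on the orbifold and its centers are invariant by the local flows of $\eta$. We conclude by the first paragraph.
\end{proof}

\section{Radial points}\label{sec:radial}

\subsection{Definition and first properties}
Let $\pi:(M,D)\to(\C^3,0)$ be a reduction. At $q\in D$, complete $e_1,\dots,e_r$ to a system of coordinates by adding functions $y_l$. The vector fields $e_i\partial_{e_i}$ and $\partial_{y_l}$ form a frame of the logarithmic tangent bundle, and $\eta$ is a section of this bundle. In its fiber at $q$ we consider the cone
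$$
N_q=\Big\{\sum_i v_i\,e_i\partial_{e_i}\;:\;v_i\ge0,\ \sum_iv_i>0\Big\}.
$$
The restriction of the section $e_i\partial_{e_i}$ to $\{e_i=0\}$ does not depend on the coordinates. Hence neither does $N_q$.

\begin{definition}\label{def:radial}
A point $q\in D$ is {\em radial} if there are points $p_j\notin D$ tending to $q$ and numbers $\sigma_j\in\C^*$ such that $\sigma_j\eta(p_j)$ converges, in the logarithmic tangent bundle, to a vector of $N_q$. The set of radial points is denoted by $\Rad(M)$.
\end{definition}

\begin{lemma}\label{lm:radial}
The set $\Rad(M)$ is compact. If $M'\to M$ is the blow-up of finitely many zeros of $\eta$, it maps $\Rad(M')$ into $\Rad(M)$.
\end{lemma}
\begin{proof}
Normalize the limit vectors by $\sum v_i=1$. In the frame at $q$, the cones at nearby points of $D$ are faces of $N_q$. A diagonal argument then shows that $\Rad(M)$ is closed in the compact set $D$.

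Let $q'\in D'$ lie over $q$. Each $e_i$ is a unit times a monomial $\prod_k(e'_k)^{n_{ik}}$. So the blow-up induces a holomorphic map of logarithmic tangent bundles, which at $q'$ sends $e'_k\partial_{e'_k}$ to $\sum_in_{ik}\,e_i\partial_{e_i}$. This vector is non-zero, because every branch of $D'$ is mapped into $D$. Hence $N_{q'}$ is sent into $N_q$.
\end{proof}

\subsection{Existence of radial points}

\begin{proposition}\label{pro:existence}
Every reduction of $\xi$ has a radial point.
\end{proposition}
\begin{proof}
Cover $D$ by finitely many charts with coordinates as above. In each of them take, outside $D$, the continuous vector field $\sum_i\log|e_i|\cdot e_i\partial_{e_i}$, and average it over the group of the chart. Glue these fields by a partition of unity and divide the result by $\log|x|$. We get a continuous vector field $R$ on a punctured neighborhood of $0\in\C^3$.

Under a change of coordinates, $\log|e_i|$ changes by a bounded function, and $e_i\partial_{e_i}$ changes by $e_i$ times a logarithmic vector field. The product $e_i\log|e_i|$ is bounded. Therefore, near any $q\in D$ and in any logarithmic frame at $q$,
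\begin{equation}\label{eq:R}
R=\sum_i\frac{\log|e_i|}{\log|x|}\;e_i\partial_{e_i}+o(1).
\end{equation}
Let $n_i\ge1$ be the exponents of $\mu$. The coefficients $v_i=\log|e_i|/\log|x|$ are positive and $\sum n_iv_i\to1$. Thus every sequence tending to $q$ has a subsequence along which $R$ converges to a vector of $N_q$.

It also follows from (\ref{eq:R}) that $R\mu/\mu\to1$ and $R\hat x\to0$ as we approach $q$. Since $D$ is compact, in the coordinates of $\C^3$ this gives
$$R(x)=x+o(|x|).$$
So $R$ has degree one on small spheres. The degree of $\xi$ on these spheres is its Milnor number, which is at least two because the linear part is not invertible. The linear homotopy between $\xi$ and $R$ must then vanish somewhere on each small sphere. We obtain points $p_j\to0$ at which $\xi$ and $R$ are proportional. A subsequence converges in $M$ to a point of $D$, and this point is radial.
\end{proof}

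\subsection{The three types}
We say that $q\in D$ is {\em logarithmically singular} if $\eta$ vanishes at $q$ as a section of the logarithmic tangent bundle. In this case $\eta(q)=0$ and $(\eta e_i/e_i)(q)=0$ for every $i$. The covectors $de_i$ are then eigenvectors of the linear part, with eigenvalue zero. Since $\eta$ is elementary, it has one or two non-zero eigenvalues, counted with multiplicity.

At such a point $\eta$ has a unique {\em formal center manifold}: a smooth formal invariant submanifold tangent to the generalized kernel of the linear part. The $de_i$ vanish on the other generalized eigenspaces, so they remain independent on this kernel. Thus the center manifold is transversal to the branches of $D$ and to their intersections.

If a radial point is not logarithmically singular, the logarithmic vector $\eta(q)$ is a multiple of a vector of $N_q$. Hence every radial point is of one of the following types:
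\begin{enumerate}[(I)]
\item After multiplying $\eta$ by a constant, its logarithmic value at $q$ belongs to $N_q$. We say that $q$ is a {\em node}.
\item The point $q$ is logarithmically singular, and its center manifold is a curve.
\item The point $q$ is logarithmically singular, and its center manifold is a surface.
\end{enumerate}
A node need not be hyperbolic. Some of the $v_i$ may be zero, and nothing is assumed on the remaining eigenvalues.

\section{Formal separatrices}\label{sec:formal}

A {\em formal separatrix} of $\xi$ is a non-zero formal curve $\hat\gamma(u)\in(u\C[[u]])^3$ such that $\xi(\hat\gamma)$ is proportional to $\hat\gamma'$. In a reduction, a formal curve that is invariant by $\eta$, passes through a point of $D$ and is not contained in $D$ projects to a formal separatrix. In particular, a radial point of type (II) provides one.

\subsection{Solutions on sectors}
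Let $F$ be holomorphic at the origin of $\C\times\C^n$, and let $\hat y\in(u\C[[u]])^n$ be a formal solution of
\begin{equation}\label{eq:system}
u^{\nu}\,\frac{dy}{du}=F(u,y).
\end{equation}
By the Hukuhara--Turrittin theorem, the formal solutions of the linearized system along $\hat y$ have exponential parts $e^{Q_1},\dots,e^{Q_n}$. The $Q_j$ are polynomials without constant term in a root of $1/u$. Let $k_j$ be the degree of $Q_j$ in $1/u$, with $k_j=0$ if $Q_j=0$, and let $k=\max k_j$. A direction on the Riemann surface of the logarithm is {\em singular for $Q_j\neq0$} if the leading term of $Q_j$ is real and negative along it. Consecutive singular directions for $Q_j$ are at distance $2\pi/k_j$.

We use the following form of the multisummability theorem. See \cite{Bal} for the gluing of the sums in neighboring directions.

\begin{theorem}[Braaksma \cite{Bra}, Ramis--Sibuya \cite{Ram-S}]\label{th:sum}
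If $k=0$, then $\hat y$ converges. Assume that $k>0$ and that the interval $(\theta_1,\theta_2)$ contains no singular direction. Then, for every small $\eps>0$, the system (\ref{eq:system}) has a holomorphic solution asymptotic to $\hat y$ on a sector of small radius given by
$$
\theta_1-\frac{\pi}{2k}+\eps<\arg u<\theta_2+\frac{\pi}{2k}-\eps .
$$
\end{theorem}

\subsection{Convergence of formal separatrices}

\begin{proposition}\label{pro:formal}
Every formal separatrix of $\xi$ is contained in a separatrix. The latter is the image of a non-constant solution $x(t)$ of $\xi$ which is holomorphic on $\{|t|>\rho\}\cup\{\infty\}$ for some $\rho$, with $x(\infty)=0$.
\end{proposition}
\begin{proof}
After permuting the coordinates and reparametrizing, we may write $\hat\gamma=(u^\ell,\hat\gamma_2,\hat\gamma_3)$. Replacing $u$ by $u^3$, we may also assume that $\hat\gamma=O(u^3)$. The singularity is isolated, so $\xi(\hat\gamma)\neq0$ and
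$$
\xi(\hat\gamma)=\hat a(u)\,\hat\gamma'(u),\qquad \hat a(u)=c\,u^{p+1}+\cdots,\quad c\ne0,\quad p\ge0 .
$$
Let $L$ be the linear part of $\xi$. If $p=0$, the leading coefficient of $\hat\gamma$ is an eigenvector of $L$ with a non-zero eigenvalue. Since $L$ is nilpotent, we have $p\ge1$.

\smallskip
{\em First step: the degrees are smaller than $p$.} The variational system along $\hat\gamma$ is
$$
\hat a(u)\,\frac{dV}{du}=D\xi(\hat\gamma)\,V=\big(L+O(u^3)\big)V .
$$
Take a basis in which $L$ is strictly upper triangular, and put $V=\operatorname{diag}(1,u,u^2)W$. The entry $(i,j)$ of the matrix is multiplied by $u^{j-i}$, so that the matrix becomes $O(u)$. We obtain $u\,dW/du=O(u^{1-p})\,W$. Hence the exponential parts of the variational system have degree at most $p-1$.

\smallskip
{\em Second step: a wide sector.} The series $(\hat\gamma_2,\hat\gamma_3)$ is a formal solution of
$$
\xi_1(u^\ell,x_2,x_3)\,\frac{dx_i}{du}=\ell u^{\ell-1}\xi_i(u^\ell,x_2,x_3),\qquad i=2,3 .
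$$
Write $(x_2,x_3)=P(u)+u^Ny$, where $P$ is the $N$-jet of this series and $N$ is greater than the order of $\xi_1(\hat\gamma)\ne0$. Then $\xi_1$ becomes a power of $u$ times a unit, and we get a system (\ref{eq:system}) with $n=2$. Up to multiplication by $u^N$, its linearization is the quotient of the variational system by the solution $\xi(\hat\gamma)$. Therefore its degrees satisfy $k_2\le k_1=k<p$, after ordering them.

Suppose that $k>0$. Between two consecutive singular directions for $Q_1$ there is at most one singular direction for $Q_2$, because $2\pi/k_2\ge2\pi/k_1$. So some open interval of length $\pi/k$ contains no singular direction. Theorem~\ref{th:sum} gives a solution on a sector of opening $2\pi/k-2\eps$, which is greater than $2\pi/p$ for small $\eps$. If $k=0$, we have a solution on sectors of any opening.

In both cases we obtain a holomorphic curve $\gamma(u)$, asymptotic to $\hat\gamma$ on a sector of opening greater than $2\pi/p$, such that
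$$\xi(\gamma)=a(u)\gamma'(u),\qquad a(u)=c\,u^{p+1}(1+o(1)).$$

\smallskip
{\em Third step: a full turn in time.} Along $\gamma$, the time is
$$t(u)=\int\frac{du}{a(u)}=-\frac{1+o(1)}{pc\,u^{p}} .$$
By Rouch\'e's theorem it has a holomorphic inverse $u(t)$ on a sector of opening greater than $2\pi$, for $|t|$ large. Then $x(t)=\gamma(u(t))$ is a solution of $\xi$ on this sector, and it tends to $0$ as $t\to\infty$. A full circle in the sector gives a path that is closed in time. By semicompleteness, the two determinations of $x(t)$ agree where the sector overlaps itself.

Thus $x(t)$ is single valued and bounded near $t=\infty$, and it extends holomorphically there. Its image is a separatrix. The equations of this curve vanish on $\gamma$ over a subsector, hence they vanish on $\hat\gamma$.
\end{proof}

\begin{remark}\label{rk:dim4}
The dimension is essential in the second step. In $\C^4$ there may be three exponential parts of the same degree $k$ whose singular directions are equally spaced. Theorem~\ref{th:sum} then gives only openings smaller than $5\pi/(3k)$, which need not exceed $2\pi/p$.
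\end{remark}

\section{Nodes and center surfaces}\label{sec:closed}

\subsection{Nodes}

\begin{proposition}\label{pro:node}
If a reduction of $\xi$ has a node, then $\xi$ has a separatrix.
\end{proposition}
\begin{proof}
Let $q$ be a node. We have $\eta(q)=0$, and the numbers $v_i=(\eta e_i/e_i)(q)$ are non-negative and not all zero. Put
$$\beta=\frac{\eta\mu}{\mu}(q),\qquad\kappa=\frac{\eta g}{g}(q).$$
By (\ref{eq:cofactor}), $\beta>0$ and $\kappa$ is real.

\smallskip
{\em First step: $\kappa>0$.} Choose $l$ with $\hat x_l(q)\ne0$. By induction on $j$,
$$
(\xi^jx_l)\circ\pi=g^j\mu\,F_j,\qquad F_j(q)=\beta(\beta+\kappa)\cdots\big(\beta+(j-1)\kappa\big)\,\hat x_l(q),
$$
with $F_j$ holomorphic. The function $\xi x_l$ vanishes at the origin, so its pull-back is divisible by $\mu$. Hence $g$ is holomorphic and $\kappa\ge0$. It follows that $F_3$ is a unit. The linear part of $\xi$ is nilpotent, so $\xi^3x_l$ has order at least two and its pull-back is divisible by $\mu^2$. Thus $\mu$ divides $g^3$, and $3\kappa\ge\beta>0$.

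\smallskip
{\em Second step: the leaves are periodic.} Let $\phi_s$ be the flow of $\eta$. It is defined for $s$ in any prescribed disc, on a sufficiently small neighborhood of $q$. Along its orbits outside $D$ we have $dt=ds/g$. The function
$$
\tau(p,s)=\int_0^s\frac{g(p)}{g(\phi_\sigma p)}\,d\sigma
=\int_0^s\exp\Big(-\int_0^\sigma\frac{\eta g}{g}(\phi_{\sigma'}p)\,d\sigma'\Big)d\sigma
$$
is holomorphic also for $p\in D$, and $\tau(q,s)=(1-e^{-\kappa s})/\kappa$ has a simple zero at $s=2\pi i/\kappa$. So there is a holomorphic function $s(p)$ with $s(q)=2\pi i/\kappa$ and $\tau(p,s(p))=0$.

The map $h(p)=\phi_{s(p)}(p)$ is a germ of biholomorphism fixing $q$. For $p\notin D$, the points $\pi(p)$ and $\pi(h(p))$ are joined by a path that is closed in time. Therefore $\pi\circ h=\pi$. The fibers of $\pi$ outside $D$ have bounded cardinality, so $h^d$ is the identity for some $d\ge1$. Put $T=\sum_{j=0}^{d-1}s\circ h^j$. Then
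$$\phi_{T(p)}(p)=p,\qquad T(q)=2\pi i\,d/\kappa.$$
Differentiating the first identity along $\eta$ gives $\eta T=0$. Consequently, the flow $\psi_s$ of $\eta_1=T\eta/(2\pi i)$ satisfies $\psi_{2\pi i}=\mathrm{id}$.

\smallskip
{\em Third step: linearization.} The linear part of $\eta_1$ is diagonalizable with integer eigenvalues. Each $de_i$ is an eigenvector, with eigenvalue $n_i=dv_i/\kappa\ge0$. Complete the $e_i$ to coordinates whose differentials at $q$ are eigenvectors. Replace each coordinate $f$, with eigenvalue $n$, by
$$\int_0^1e^{-2\pi i n\theta}\,f\circ\psi_{2\pi i\theta}\,d\theta .$$
In the new coordinates $\eta_1$ is linear and diagonal. The $e_i$ are still equations of the branches of $D$, since these branches are invariant.

For $\delta>0$ small and $|w|<1$, consider the curve given by $e_i=\delta w^{n_i}$, with all the other coordinates equal to zero. It is invariant. It lies outside $D$ for $w\ne0$, and it meets $D$ at $w=0$ because some $n_i$ is positive. Its image by $\pi$ is a separatrix.
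\end{proof}

\subsection{Preparation along a center surface}
We need Seidenberg's theorem \cite{Sei} in the following form (see \cite{Can-C-D}). Consider a formal planar foliation together with a normal crossings divisor. A point is {\em adapted} in either of these cases:
\begin{itemize}
\item The foliation is regular. In suitable formal coordinates it is generated by $\partial_w$, and the divisor is contained in $\{uw=0\}$.
\item The singularity is simple, that is, its eigenvalues are not both zero and their quotient is not a positive rational number. Moreover, the divisor is contained in the union of its two formal separatrices.
\end{itemize}
If one repeatedly blows up all the points that are not adapted, the process stops after finitely many steps.

\begin{lemma}\label{lm:preparation}
Assume that $\xi$ has no formal separatrix, and let $q$ be a radial point of type {\rm(III)}. There is a finite sequence of blow-ups of zeros of $\eta$ lying over $q$ after which the following holds. At every logarithmically singular point over $q$ there are holomorphic coordinates $(u,w,z)$ in which
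\begin{equation}\label{eq:prepared}
\eta=(mA+zA_1)\,u\partial_u+(mB+zB_1)\,\partial'+(mH+zH_1)\,\partial_z .
\end{equation}
Here $m$ is a non-constant monomial in the equations of $D$, the functions $A,B,H$ depend only on $(u,w)$, and $H(0)=0$. The number $\lambda=H_1(0)$ is the only non-zero eigenvalue. Moreover, one of the following occurs:
\begin{enumerate}[(a)]
\item $D=\{u=0\}$, $\partial'=\partial_w$ and $B(0)\ne0$.
\item $D=\{uw=0\}$, $\partial'=w\partial_w$ and $(A(0),B(0))\ne(0,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sigma$ be the formal center surface at $q$ and let $\lambda$ be the non-zero eigenvalue. The zeros of $\eta$ are contained in $D$, so a power of the equation of $D$ belongs to the ideal of the coefficients of $\eta$. Hence $\eta|_\Sigma$ is not zero, and it can vanish only along formal curves contained in $D$. We apply Seidenberg's process to the foliation that it defines and to the divisor $D\cap\Sigma$.

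A point of $D\cap\Sigma$ where $\eta$ does not vanish is adapted, since $\eta$ is tangent to $D$. So all the centers are zeros of $\eta$, and we blow them up in the ambient space. As $\Sigma$ and the process are canonical, the centers are invariant by the group of the chart.

When we blow up a zero with eigenvalues $0,0,\lambda$, the zeros on the new component of the divisor are the eigendirections. At the direction of $\lambda$ the new equation $e$ satisfies $\eta e/e=\lambda$, so this point is not logarithmically singular. The other zeros lie on the strict transform of $\Sigma$. They have eigenvalues $0,0,\lambda$, and that strict transform is their center surface. By induction, every logarithmically singular point $q'$ over $q$ in the final space is an adapted point of the strict transform of $\Sigma$. We keep the notation $\Sigma$ for it.

Choose coordinates $(u,w,z_0)$ at $q'$ such that $du$ and $dw$ vanish on the eigendirection of $\lambda$, the covector $dz_0$ vanishes on the tangent plane of $\Sigma$, and $D$ is $\{u=0\}$ or $\{uw=0\}$. Let $\partial'$ be $\partial_w$ or $w\partial_w$ accordingly. The greatest common divisor of the two coefficients of $\eta|_\Sigma$ in the frame $(u\partial_u,\partial')$ is a monomial $m$ in the equations of $D$. Write $\eta|_\Sigma=mZ$.

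There is no formal invariant curve through $q'$ outside $D$. By the description of adapted points, only two cases are then possible. Either $D$ has one branch and $Z$ is regular and tangent to it, or $D$ has two branches and the logarithmic coefficients of $Z$ do not both vanish at $q'$. In both cases $m(q')=0$, because $q'$ is logarithmically singular.

Now put $z=\eta z_0/\lambda$. It has the same differential as $z_0$ at $q'$, so $(u,w,z)$ are coordinates. Let $\mm$ be the maximal ideal of $\C[[u,w]]$. Since $z_0|_\Sigma\in\mm^2$, we have
$$z|_\Sigma=mZ(z_0|_\Sigma)/\lambda\in m\,\mm .$$
Thus $\Sigma$ is a graph $z=\varphi(u,w)$ with $\varphi\in m\mm$. The restrictions of a function to $\Sigma$ and to $\{z=0\}$ are therefore congruent modulo $m\mm$.

Applied to the first two logarithmic coefficients of $\eta$, this shows that their restrictions to $\{z=0\}$ are $mA$ and $mB$, where $A(0)$ and $B(0)$ are the coefficients of $Z$ at $q'$. For the third one, we have $(\eta z)|_\Sigma=mZ\varphi\in(m^2)\subset m\mm$, because $Z$ preserves the ideal $(m)$. So its restriction to $\{z=0\}$ is $mH$ with $H(0)=0$. The functions $A,B,H$ converge, as they are quotients of convergent series by a monomial.
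\end{proof}

\subsection{A closed path along which volume is not preserved}

\begin{proposition}\label{pro:surface}
A point $q$ of a reduction at which $\eta$ has the form described in Lemma~\ref{lm:preparation} is not radial.
\end{proposition}
\begin{proof}
Assume that $q$ is radial, and take $p_j$ and $\sigma_j$ as in Definition~\ref{def:radial}.

\smallskip
{\em First step: the signs on the center surface.} Along the sequence $p_j$, the last coefficient $\sigma_j(mH+zH_1)$ tends to zero. Hence $\sigma_jz=o(1)+o(|\sigma_jm|)$. The first two coefficients of $\sigma_j\eta$ are then
$$\sigma_jm\,\big((A(0),B(0))+o(1)\big)+o(1).$$
It follows that $(A(0),B(0))$ is proportional to the vector of $N_q$ to which they converge. This excludes case (a), where the second component of that vector is zero. So $D=\{uw=0\}$. After multiplying $\eta$ by a constant and dividing $g$ by it, we have
$$(A(0),B(0))=(v_1,v_2),\qquad v_1,v_2\ge0,\quad v_1+v_2>0 .$$

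\smallskip
{\em Second step: the divergence.} Let $J$ be the Jacobian of $\pi$ in the coordinates $(u,w,z)$. Then
$$
(\dv\xi)\circ\pi=g\,\Lambda,\qquad \Lambda=\dv\eta+\frac{\eta J}{J}+\frac{\eta g}{g}.
$$
The point $q$ is logarithmically singular, so the last two terms vanish at $q$ by (\ref{eq:cofactor}). Hence $\Lambda(q)=\lambda\ne0$. On the other hand, $\dv\xi$ vanishes at the origin, since the linear part of $\xi$ is nilpotent. Therefore $\mu$ divides $g$.

Write $m=u^aw^b$. The function $g$ is a unit times $u^{a'}w^{b'}$, with $a',b'\ge1$. Put
$$
\alpha=av_1+bv_2,\qquad\kappa=(a+a')v_1+(b+b')v_2 .
$$
We have proved that $0\le\alpha<\kappa$.

\smallskip
{\em Third step: choice of the paths.} We follow the vector field $\eta/m$, with time $s$. Along its orbits, $dt=ds/(gm)$. Define
$$
\Phi(s)=\int_0^se^{-\alpha\sigma}\,d\sigma,\qquad s_\pm=1\pm\frac{i\pi}{\kappa}.
$$
If $\alpha>0$, then $\Phi$ maps the strip $|\im s|<\pi/\alpha$ biholomorphically onto $\C\setminus[1/\alpha,\infty)$. If $\alpha=0$, it is the identity, and the strip is understood to be $\C$. In both cases the image is star-shaped with respect to $0$. Since $\alpha<\kappa$, the points $s_\pm$ belong to the strip. The numbers $\Phi(s_\pm)$ are conjugate, have positive real part, and are distinct. In particular $\im\Phi(s_+)\ne0$.

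Fix a small real number $\theta\neq0$ and small closed discs $\Delta_\pm$ in the strip, centered at $s_\pm$, on which $\re(e^{i\theta}\Phi)>0$. For $s_*\in\Delta_+\cup\Delta_-$, the {\em arm} ending at $s_*$ is the path $s(\rho)$ defined by
$$\Phi(s(\rho))=\rho\,\Phi(s_*),\qquad 0\le\rho\le1 .$$
The arms have bounded length. As $m$ is not constant, for every small $\eps>0$ we can choose an initial point $(u_0,w_0,0)$ such that
$$
|u_0|=|w_0|=\eps,\qquad \lambda/m_0=-|\lambda/m_0|\,e^{i\theta}.
$$
The subscript $0$ denotes values at this point.

\smallskip
{\em Fourth step: the solution exists along all the arms.} Put $\zeta=z/m$, and denote $d/ds$ by a dot. By (\ref{eq:prepared}),
$$
\dot u/u=A+\zeta A_1,\qquad \dot w/w=B+\zeta B_1,\qquad m\dot\zeta=(H_1-\dot m)\,\zeta+H .
$$
Let $\delta>0$ be small. As long as $|\zeta|\le\delta$ along an arm, the first two equations give
$$u,w=O(\eps),\qquad m=m_0e^{\alpha s}\big(1+O(\delta+\eps)\big).$$
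We also have $H_1-\dot m=\lambda+O(\eps)$ and $H=O(\eps)$. Since $ds/d\rho=\Phi(s_*)e^{\alpha s}$, the third equation becomes
$$
\frac{d\zeta}{d\rho}=\frac{\lambda\,\Phi(s_*)}{m_0}\Big(\big(1+O(\delta+\eps)\big)\,\zeta+O(\eps)\Big).
$$
All the constants are independent of the arm, of $\delta$ and of $\eps$.

By our choices, the argument of $\lambda\Phi(s_*)/m_0$ stays in a fixed compact subinterval of $(\pi/2,3\pi/2)$. So, if $\delta$ is fixed small enough, there is a constant $C$ such that $|\zeta|$ decreases whenever $C\eps<|\zeta|\le\delta$. Since $\zeta$ starts at $0$, for small $\eps$ we have $|\zeta|\le C\eps<\delta$ throughout. The solution is thus defined on the whole arm, it stays near $q$ and outside $D$, and it depends holomorphically on $s_*$.

Going back to the first two equations with $\zeta=O(\eps)$, we get, uniformly on the arms as $\eps\to0$,
\begin{equation}\label{eq:asymptotics}
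m=m_0e^{\alpha s}(1+o(1)),\qquad gm=g_0m_0e^{\kappa s}(1+o(1)),\qquad\Lambda=\lambda+o(1).
\end{equation}

\smallskip
{\em Fifth step: closing the path.} Let $t(s_*)$ be the integral of $dt$ along the arm ending at $s_*$. By (\ref{eq:asymptotics}), $g_0m_0\,t(s)$ converges uniformly on $\Delta_\pm$ to $(1-e^{-\kappa s})/\kappa$. This function is not constant, and it takes the same value at $s_+$ and at $s_-$. By Hurwitz's theorem there is a point $s'_+$, tending to $s_+$ as $\eps\to0$, with $t(s'_+)=t(s_-)$.

Run backwards along the arm ending at $s_-$, and then forwards along the arm ending at $s'_+$. The image by $\pi$ of the corresponding piece of orbit is a path $\gamma$ that is closed in time. By (\ref{eq:asymptotics}),
$$
\int_\gamma\dv\xi\,dt=\int\frac{\Lambda\,ds}{m}
=\frac{\lambda}{m_0}\big(\Phi(s_+)-\Phi(s_-)+o(1)\big).
$$
The real part of this number is
$$
|\lambda/m_0|\,\big(2\sin\theta\cdot\im\Phi(s_+)+o(1)\big),
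$$
which is not zero for small $\eps$. This contradicts Lemma~\ref{lm:divergence}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We now drop the assumption on the linear part, and we restate Theorem~\ref{th:main} with the additional information that the proof provides.

\begin{theorem}\label{th:main2}
Let $\xi$ be a semicomplete holomorphic vector field on a neighborhood of $0\in\C^3$, with an isolated singularity at the origin.
\begin{enumerate}[(i)]
\item The vector field $\xi$ has a separatrix.
\item If the linear part of $\xi$ is nilpotent, every formal separatrix is contained in a separatrix, and every separatrix is the image of a solution that is holomorphic at $t=\infty$.
\item If the linear part of $\xi$ is zero, every separatrix is smooth and is tangent to a vector $c\ne0$ with $\xi^{(2)}(c)=-c$, where $\xi^{(2)}$ is the quadratic part of $\xi$. In particular, $\xi^{(2)}\ne0$.
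\end{enumerate}
\end{theorem}
\begin{proof}
Item (ii) is Proposition~\ref{pro:formal}.

Let us prove (i). Suppose first that there is a non-zero eigenvalue, and take one, $\lambda$, of maximal modulus. No multiple $n\lambda$ with $n\ge2$ is an eigenvalue. By the theorem of Briot and Bouquet (see \cite{Car-S}), an eigenvector of $\lambda$ is then tangent to a separatrix.

Suppose now that the linear part is nilpotent and, by contradiction, that there is no separatrix. By Proposition~\ref{pro:formal} there is no formal separatrix either, and by Lemma~\ref{lm:reduction} there is a reduction $\pi:(M,D)\to(\C^3,0)$. No reduction of $\xi$ has a radial point of type (I), by Proposition~\ref{pro:node}. None has a radial point of type (II), since its center curve would give a formal separatrix.

To each $q\in D$ we attach a reduction $M_q\to M$. If $q$ is not radial, we take $M_q=M$. If $q$ is radial, it is of type (III), and we let $M_q$ be given by Lemma~\ref{lm:preparation}. A radial point of $M_q$ over $q$ would be logarithmically singular, so it would have the form (\ref{eq:prepared}). This is ruled out by Proposition~\ref{pro:surface}. Hence the image $K_q\subset D$ of $\Rad(M_q)$ does not contain $q$.

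The sets $K_q$ are compact by Lemma~\ref{lm:radial}, and their intersection is empty. So there are distinct points $q_1,\dots,q_N$ such that
$$K_{q_1}\cap\dots\cap K_{q_N}=\emptyset.$$
The modifications $M_{q_i}\to M$ take place over distinct points. Performing all of them, we get a reduction $M'$ which is obtained from each $M_{q_i}$ by blowing up zeros of $\eta$. By Lemma~\ref{lm:radial}, the image of $\Rad(M')$ in $D$ is contained in every $K_{q_i}$. Thus $\Rad(M')$ is empty, which contradicts Proposition~\ref{pro:existence}. This proves (i).

Finally, assume that the linear part is zero. By (ii), any separatrix is the image of a solution
$$x(t)=c\,t^{-n}+O(t^{-n-1}),\qquad c\ne0,\quad n\ge1 .$$
The equation $x'(t)=\xi(x(t))$ reads
$$
-n\,c\,t^{-n-1}+O(t^{-n-2})=\xi^{(2)}(c)\,t^{-2n}+O(t^{-2n-1}).
$$
This forces $2n\le n+1$. Hence $n=1$ and $\xi^{(2)}(c)=-c$. The curve is smooth, because it is parametrized by $1/t$ with non-zero derivative.
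\end{proof}

Theorem~\ref{th:main} follows from items (i) and (iii).

\begin{proof}[Proof of Corollary~\ref{cor:complete}]
A complete vector field is semicomplete near $p$, so the first assertion is Theorem~\ref{th:main}. If all the eigenvalues are zero, Theorem~\ref{th:main2} gives a non-constant solution which is holomorphic at $t=\infty$ and takes the value $p$ there. By completeness it extends to all $t\in\C$. It defines a non-constant holomorphic map from the Riemann sphere, whose image is an invariant rational curve through $p$. A Stein manifold contains no such curve.
\end{proof}

\end{document}
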